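\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\title{Beyond $(\log n/\log\log n)^2$ for the Multiphase Problem,\\ and the Limits of the Multiphase Program}
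\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharper translation from one-way discrepancy to dynamic cell-probe lower bounds. Our main application is the Multiphase Problem for Inner Product, in which:
\begin{itemize}
\item Polynomially many sets $S_1,\dots,S_m\subseteq[n]$ are public.
\item Elements are inserted into $T\subseteq[n]$, with $t_u$ probes to $w$-bit cells per insertion.
\item A query $Q\in[m]$ returns $|S_Q\cap T| \bmod 2$ after $t_q$ probes.
\end{itemize}
We show that every deterministic data structure has
\[
t_q=\Omega\left(\frac{\log^2 n}{\log B\cdot\log(B\log\log n)}\right),\qquad B=2+\frac{t_u(w+\log\log n)}{\log^2 n}.
\]
The best previous trade-off was $t_q=\Omega((\log n/\log(t_uw))^2)$. With logarithmic word size and update time we obtain $t_q=\Omega(\log^2n/\log\log\log n)$. In the bit-probe model we obtain $\max\{t_u,t_q\}=\Omega((\log n/\log\log\log n)^2)$.

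We then disprove two strong forms of the Multiphase Conjecture. For any polynomial number of public sets, update time $n^{\eps}$ and query time $n^{1-\delta}$ suffice. Moreover, for every $\eps>0$ and every sufficiently large polynomial $m$, the Multiphase Communication Game has a protocol with $o(m)$ bits of advice and $n^\eps$ bits of communication, both for Disjointness and for Inner Product. The Multiphase Conjecture itself remains open.
\end{abstract}

\section{Introduction}

We study the following dynamic problem, which goes back to \Patrascu~\cite{Pat10}.
\begin{itemize}
\item Sets $S_1,\dots,S_m\subseteq[n]$ are fixed and known to every operation.
\item A set $T\subseteq[n]$, initially empty, receives insertions. Each takes time $t_u$.
\item At any point a query $Q\in[m]$ may ask for $f(S_Q,T)$, to be returned in time $t_q$.
\end{itemize}
Time is measured in the cell-probe model \cite{Yao81}: an operation pays for each $w$-bit memory cell that it reads or writes, and for nothing else. The case $w=1$ is the bit-probe model. A lower bound for public sets also holds for the explicit problem in which the sets are an input to be preprocessed.

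The Multiphase Conjecture asserts that $\max\{t_u,t_q\}\ge n^{\Omega(1)}$ for some polynomial $m$, when $f$ is Disjointness. The same is conjectured for Inner Product mod~2. Ko \cite{Ko25} proved $t_q=\Omega(\log^{3/2}n/\log^2(t_uw))$ for all $f$ that are hard for one-way communication. He later proved $t_q=\Omega((\log n/\log(t_uw))^2)$ for Inner Product and other functions of small discrepancy \cite{Ko26a}. We improve this trade-off, and we show that the strongest bounds one might hope for are false.

\subsection{Our Result}

Our lower bound applies to a generalized Multiphase Problem with $k$-bit updates. Let $\Sigma=\{0,1\}^k$ and $f:\mathcal S\times\Sigma^{\le N}\to\{\pm1\}$, and let $S_1,\dots,S_m\in\mathcal S$ be public. An update appends a symbol to a string $x$, which is initially empty. A query $Q$ returns $f(S_Q,x)$.

For $\tau\le N$ and an interval $I\subseteq[\tau]$, an \emph{$I$-set} is a set of strings in $\Sigma^\tau$ that agree outside $I$.

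\begin{definition}\label{def:hard}
The function $f$ is \emph{hard} under a distribution $\cD$ on $\mathcal S$ if every $I$-set $\cX$ with $|I|\ge N^{1/3}$ and $|\cX|\ge 2^{k|I|/2}$ satisfies
\[
\E_{S\sim\cD}\,\bigl|\E_{x\in\cX}f(S,x)\bigr|\le 2^{-\log^3N}.
\]
\end{definition}

The left side is a one-way discrepancy, as in \cite{Ko25}. Our hypothesis is quantitatively stronger than the one there, and Inner Product satisfies it with much room to spare.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $f$ be hard under $\cD$, let $1\le k\le N^{1/10}$, and let $m\ge N^2$. With probability $1-o(1)$ over independent $S_1,\dots,S_m\sim\cD$, every deterministic data structure for the generalized Multiphase Problem satisfies
\[
t_q\ge \frac{c\log^2N}{\log B\cdot\log(B\log\log N)},\qquad\text{where}\quad B=2+\frac{t_u(w+\log\log N)}{k\log N}.
\]
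\end{theorem}

\begin{corollary}\label{cor:ip}
Let $m\ge n^\gamma$ for a constant $\gamma>0$. There are sets $S_1,\dots,S_m$ for which every deterministic data structure for the Multiphase Problem with Inner Product satisfies
\[
t_q=\Omega\left(\frac{\log^2 n}{\log B\cdot\log(B\log\log n)}\right),\qquad\text{where}\quad B=2+\frac{t_u(w+\log\log n)}{\log^2 n}.
\]
In particular:
\begin{enumerate}
\item If $w=O(\log n)$ and $t_u=O(\log n)$, then $t_q=\Omega(\log^2n/\log\log\log n)$.
\item For every $w$, $\max\{t_u,t_q\}=\Omega\bigl((\log n/\log(w+\log\log n))^2\bigr)$. In the bit-probe model this is $\Omega((\log n/\log\log\log n)^2)$.
\end{enumerate}
\end{corollary}

How high can such bounds go? There are two obvious solutions: scan $T$ at query time, or write down all $m$ answers. For random sets, a counting argument shows that $\F_2$-linear data structures for Inner Product cannot do much better. The natural goal is to prove this for all data structures. We disprove it at both ends of the trade-off.

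\begin{theorem}\label{thm:update}
For all $\gamma\ge1$ and $\eps\in(0,1)$ there is $\delta>0$ such that the following holds for large $n$. For any $m\le n^\gamma$ public sets, a deterministic, non-adaptive bit-probe data structure returns $|S_Q\cap T|$ exactly, with $t_u\le n^\eps$ and $t_q\le n^{1-\delta}$.
\end{theorem}

\begin{theorem}\label{thm:query}
For all $C\ge1$ and $\eps\in(0,1)$ there is $\gamma$ such that the following holds for large $n$. For any $m\ge n^\gamma$ public sets, $T$ can be encoded in $m/n^C$ bits so that each $|S_Q\cap T|\bmod 2$ is determined by $n^\eps$ non-adaptive bit probes. The same holds for Disjointness.
\end{theorem}

\subsubsection{Comparison with Previous Results}

The chronogram method of Fredman and Saks \cite{FS89} gives bounds of $\Omega(\log n/\log\log n)$, and \Patrascu\ and Demaine \cite{PD06} reached $\Omega(\log n)$. The level $(\log n/\log\log n)^2$ was attained by \Patrascu\ and Tarni\c{t}\u{a} \cite{PT07} for bit probes, and by Larsen \cite{Lar12} for cell probes with word-sized answers. For Boolean answers, the $\widetilde\Omega(\log^{3/2}n)$ bounds of \cite{LWY20,LY25,Ko25} were raised to the same level in \cite{Ko26a}. Later work reaches it for Disjointness, amortized updates, sparse sets and range parity \cite{Ko26b,Ko26c,Ko26d,Ko26e}.

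Corollary~\ref{cor:ip} passes this level in two regimes. For $w=\log^{o(1)}n$ it does so for $\max\{t_u,t_q\}$. To our knowledge, it is the first bit-probe bound above $(\log n/\log\log n)^2$ for an explicit dynamic Boolean problem with $O(\log n)$-bit operations. For $w=\Theta(\log n)$ it does so for $t_q$ whenever $t_u\le\log^{1+o(1)}n$. For $w=\Theta(\log n)$ and $t_u\ge\log^{1+\Omega(1)}n$ it only matches \cite{Ko26a}. We treat deterministic worst-case data structures only. As in \cite{PT07,Ko26c}, we use that the time of the query is not announced in advance.

\paragraph{Multiphase Program}
\Patrascu\ proposed to attack his conjecture through a communication game. Alice knows $(\vec S,Q)$, Bob knows $(T,Q)$, and Merlin knows $(\vec S,T)$. Merlin sends advice to Bob, and then Alice and Bob communicate to compute $f(S_Q,T)$. For Disjointness, Chattopadhyay, Edmonds, Ellen and Pitassi \cite{CEEP16} gave a protocol of cost $\widetilde O(\sqrt n)$. Ko and Weinstein \cite{KW20} proved a matching bound for restricted protocols.

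The Multiphase Game Conjecture, as formulated in \cite[Conjecture 1.1]{KW20}, says that for polynomial $m$, advice of length $o(m)$ forces more than $n^\eps$ bits of communication. Theorem~\ref{thm:query} refutes this for every fixed $\eps$: Merlin sends the encoding, and Bob forwards the probed bits to Alice.

We do not settle the Multiphase Conjecture. In Theorem~\ref{thm:query} the exponent of $m$ depends on $\eps$, and the advice is far longer than $n^{1+\eps}$. Both upper bounds also use free access to $\vec S$.

Theorem~\ref{thm:update} also bears on the question of Jukna and Schnitger \cite{JS11} whether non-linear gates help to compute linear operators; see Remark~\ref{rem:circuit}. The title of a very recent preprint \cite{NL26} announces that they do. We have not compared its bounds with ours, and we claim no priority for that consequence.

\subsection{Technical Contribution}

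\subsubsection{Sampling time intervals}

The previous trade-off combines the chronogram with cell sampling \cite{PTW10,Lar12} and loses a factor $\log(t_uw)$ twice. Epochs must shrink by a factor of about $t_uw$, so that all later writes can be described. Cells must be sampled at a rate of about $1/(t_uw)$, so that the sample is shorter than the epoch's input.

We reduce the first loss with the accounting of \cite{PD06,PT07}. It suffices to describe what later updates \emph{read} from the epoch, which on average is about a $1/\log N$ fraction of their probes. This accounting does not bound the number of cells that the epoch writes, so it leaves the second loss untouched.

Our new step is to sample short intervals of time instead of cells. An interval can be replayed from its inputs and from the cells that it imports from the rest of the epoch. Replaying it recovers everything it wrote, including the addresses, and the same accounting bounds its imports.

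As in \cite{Ko26a}, the simulation of a query is valid exactly when it passes a test against the true memory. We rule out such simulations with a direct union bound.

\subsubsection{Using two fields}

In both upper bounds, a query reads the values of $T$ on a small space $W_Q$ of linear forms. We split each answer into pieces, arranged so that a piece which lies outside $W_Q$ lies inside $W_{Q'}$ for many other queries $Q'$. Recovering one's own piece from those of one's neighbors is index coding \cite{BBJK11}.

If the index code were linear over the same field as the forms, the counting argument would forbid any real gain. We use a different field, with matrices of Frankl--Wilson type \cite{FW81}. This is the idea by which Lubetzky and Stav \cite{LS09} beat linear index codes, and a related idea underlies the information retrieval scheme of Dvir and Gopi \cite{DG16}. Tensor powers, split by weight as in rigidity upper bounds \cite{AW17}, then turn a constant-size gain into a polynomial one.

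\section{Preliminary}

Logarithms are binary, $H_2$ is the binary entropy function, and $\dist$ is Hamming distance.

Data structures are deterministic, and $t_u,t_q$ are worst-case bounds. In the lower bound, the initial memory may depend on $\vec S$, and the address space is unrestricted. Each operation may know $\vec S$ and the number of updates so far. All other state is kept in memory. We ask a single query at the end, so we may assume that it only reads.

\begin{fact}[Hoeffding]\label{fact:hoeffding}
If $Z$ is a sum of $s$ independent $\{0,1\}$-valued variables, then $\Pr[|Z-\E Z|>a]\le2e^{-2a^2/s}$.
\end{fact}

\begin{fact}[Interpolation]\label{fact:interp}
Over a field of characteristic greater than $D$, evaluation on $\{a\in\mathbb Z_{\ge0}^s:\sum_j a_j\le D\}$ is a bijection from the $s$-variate polynomials of degree at most $D$ to the functions on this set.
\end{fact}
\begin{proof}
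The basis $\prod_j\binom{z_j}{a_j}$ has a triangular evaluation matrix with unit diagonal.
\end{proof}

\section{Proof of Main Theorem}

Throughout this section $N$ is large. We use only the first $N^2$ queries, so assume $m=N^2$. Put $\lambda=\log N$ and $w'=w+\log\lambda$. Then
\begin{equation}\label{eq:B}
t_uw'\le Bk\lambda .
\end{equation}

\paragraph{High Level Proof Strategy}
We show that a fast data structure yields the following object, and that for random $\vec S$ no such object exists. Let $\rho=N^{-1/10}$ and $t=\lfloor\lambda^2/100\rfloor$.

\begin{definition}
A \emph{certificate} for $\vec S$ consists of an $I$-set $\cX$ with $|I|\ge N^{1/3}$ and $|\cX|\ge2^{3k|I|/4}$, a set $P_Q$ of at most $t$ cells and a sign $b_Q$ for each $Q\in[m]$, and a set $D_x$ of at most $N^{3/2}$ cells for each $x\in\cX$, such that:
\begin{enumerate}
\item[(a)] if $P_Q\cap D_x=\emptyset$, then $f(S_Q,x)=b_Q$;
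\item[(b)] for every $x\in\cX$, at least $\rho m$ queries $Q$ have $P_Q\cap D_x=\emptyset$.
\end{enumerate}
\end{definition}

\subsection{Simulation Theorem}

\begin{theorem}\label{thm:sim}
Let $c>0$ be a sufficiently small absolute constant. Suppose that a data structure for $\vec S$ has $B\le N^{1/100}$ and $t_q\le c\lambda^2/(\log B\cdot\log(B\log\lambda))$. Then $\vec S$ has a certificate.
\end{theorem}

We first choose a large absolute constant $A$, and then choose $c\le1/100$, so that $t_q\le t$. Constants in $O(\cdot)$ do not depend on $A$ or $c$. Fix powers of two
\[
\beta\in[AB^2,2AB^2),\qquad R\in[\beta\lambda^3,2\beta\lambda^3).
\]
Note that $R\le N^{1/50+o(1)}$. A \emph{scale} is a power of $\beta$ in $[N^{1/3},N/4]$. There are at least $\lambda/(2\log\beta)$ scales, and each is divisible by $\beta$ and by $R$.

\paragraph{Hard Distribution and Epochs}
Choose $X\in\Sigma^N$, an integer $\tau\in(N/2,N]$, and $Q\in[m]$, uniformly and independently. Perform the first $\tau$ updates of $X$ and then ask $Q$.

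For a scale $L$, let $J$ consist of the last $L/\beta$ updates, and let the \emph{epoch} $I$ consist of the $L$ updates before $J$. Cut $I$ into $R$ equal intervals, called \emph{chunks}. A \emph{piece} is a chunk or $J$.

A probe made in a piece $C$ is an \emph{import} if the previous probe to the same cell was made in $I\setminus C$. Let $v(C)$ be the number of imports of $C$. Let $a_Q$ be the number of cells read by the query whose last probe by an update was made in $I$.

\begin{claim}\label{cl:scale}
Some scale $L$ satisfies
\[
\E\, v(J)=O\!\left(\frac{Lt_u\log\beta}{\beta\lambda}\right),\qquad
\E\sum_{\text{chunks }C}v(C)=O\!\left(\frac{Lt_u\log R}{\lambda}\right),\qquad
\E\, a_Q=O\!\left(\frac{t_q\log\beta}{\lambda}\right).
\]
\end{claim}
\begin{proof}
Fix $X$ and consider all $N$ updates. They make at most $Nt_u$ probes, and $\tau$ takes at least $N/2$ values. Consider a probe by update $u$ to a cell that was previously probed by update $u-g$, where $g\ge1$. It can be an import only if its piece begins in $(u-g,u]$.

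Hence it is an import of $J$ for at most $\min\{g,L/\beta\}$ values of $\tau$, and only if $g\le2L$. It is an import of a chunk for at most $R\min\{g,L/R\}$ values of $\tau$, and only if $g\le L$. The scales form a geometric sequence, so
\begin{align*}
\sum_L\frac{\beta}{L}\,\E_\tau v(J)&\le2t_u\max_g\sum_{L\ge g/2}\min\{1,g\beta/L\}=O(t_u),\\
\sum_L\frac1L\,\E_\tau\sum_Cv(C)&\le2t_u\max_g\sum_{L\ge g}\min\{1,gR/L\}=O\!\left(\frac{t_u\log R}{\log\beta}\right).
\end{align*}
For fixed $\tau$, each update lies in the epochs of at most two scales. Thus $\sum_La_Q\le2t_q$.

Take expectations of all three bounds. In each of the three sums, at most a quarter of the terms exceed four times the average. So some scale satisfies all three claims.
\end{proof}

Fix this scale.

\paragraph{Records}
Arrange the probes of a piece $C$ in $|C|t_u$ slots, with $t_u$ slots per update. Cut the slots into runs of length $\lceil\lambda\rceil$. For each import in a run, write the bit $1$, its offset in the run, and the content of the cell before the probe. End each run with the bit $0$. This takes
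\[
O\bigl(w'v(C)+|C|t_u/\lambda+1\bigr)
\]
bits. If $C$ is a chunk, prepend its $k|C|$ input bits. The resulting self-delimiting string is the \emph{record} $\rec(C)$.

Suppose we know $\tau$ and the updates outside $I$. Then we know the memory $M_0$ just before $I$, and $\rec(C)$ lets us replay $C$. Indeed, a probe in $C$ either goes to a cell already probed in $C$, or is an import, or goes to a cell that still has its content from $M_0$.

By Claim~\ref{cl:scale}, inequality \eqref{eq:B}, and the trivial bound $v(C)\le|C|t_u$, for large $A$ we have
\begin{align}
\E|\rec(J)|&=O(kLB\log\beta/\beta)\le kL/120,\label{eq:J}\\
\E\sum_{\text{chunks }C}|\rec(C)|&=O(kLB\log R),\label{eq:all}\\
|\rec(C)|&=O(kLB\lambda/R)\le kL/\lambda^2\quad\text{for every chunk $C$ and every input.}\label{eq:one}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Apply Markov's inequality to \eqref{eq:J}, to \eqref{eq:all}, and to $\E_Qa_Q$, each with failure probability $1/6$. Then fix $\tau$ and the updates outside $I$ by averaging. At least half of the remaining $2^{kL}$ strings $x$ are \emph{good}, meaning that
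\[
|\rec(J)|\le kL/20,\qquad\sum_{\text{chunks }C}|\rec(C)|\le\Lambda kL,\qquad \E_Qa_Q\le a/2,
\]
where $1\le\Lambda=O(B\log R)$ and $a=O(t_q\log\beta/\lambda)$.

Fix a good $x$. A query \emph{needs} a chunk if it reads a cell that was last probed in that chunk. At least $m/2$ queries need at most $a$ chunks. Sample each chunk independently with probability $p=1/(40\Lambda)$, and consider one of these queries.

All chunks that it needs are sampled with probability at least $p^a$. By \eqref{eq:one}, their records have total length at most $t_qkL/\lambda^2\le kL/100$. Independently, with probability at least $1/2$, the records of the other sampled chunks have total length at most $kL/20$. Hence some sample has total record length at most $kL/10$ and contains all needed chunks of at least $p^am/4$ queries.

For fixed $A$, $\log\beta$ is at most a constant times $\log B$, and $\log(1/p)$ is at most a constant times $\log(B\log\lambda)$. So for small $c$ we have $a\log(1/p)\le\lambda/20$, and therefore $p^a/4\ge\rho$.

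The \emph{message} of $x$ consists of $R$ bits naming this sample, the records of the sampled chunks, and $\rec(J)$. Its length is at most $kL/5$. So some message is shared by a set $\cX$ of at least $2^{4kL/5-2}\ge2^{3kL/4}$ good strings.

From this message we build a memory $\widetilde M$. Start with $M_0$, and take the sampled chunks and $J$ in order of time. For each of them, set every cell that it probes to its content at the end of the piece, which the replay provides. Run query $Q$ on $\widetilde M$ for at most $t_q$ probes. Let $P_Q$ be the set of cells read, and let $b_Q$ be the output, or $1$ if there is none.

For $x\in\cX$, let $D_x$ be the set of cells on which $\widetilde M$ differs from the true memory after $x$. Every such cell was last probed in an unsampled chunk. Hence $|D_x|\le Lt_u\le NBk\lambda\le N^{3/2}$.

If $P_Q\cap D_x=\emptyset$, then the query runs identically on the two memories. This proves (a). If all chunks needed by $Q$ are sampled, then its true run avoids $D_x$, and again the two runs coincide. This proves (b).
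\end{proof}

\subsection{Combinatorial Lower Bound}

\begin{theorem}\label{thm:comb}
If $f$ is hard under $\cD$, then $\vec S\sim\cD^m$ has a certificate with probability $o(1)$.
\end{theorem}

Let $r=\lfloor\lambda^3\rfloor$ and $K=\lceil2r/\rho\rceil=N^{1/10+o(1)}$. Call a sequence of strings $x_1,\dots,x_j$ \emph{generic} if, for each sign $b$ and each $U\subseteq[j]$ with $|U|\le r$, the event
\[
E_{U,b}=\{S: f(S,x_i)=b\text{ for all }i\in U\}
\]
has probability at most $(3/4)^{|U|}$ under $\cD$. This notion does not depend on $\vec S$.

\begin{claim}\label{cl:generic}
Every $I$-set $\cX$ with $|I|\ge N^{1/3}$ and $|\cX|\ge2^{3k|I|/4}$ contains a generic sequence of length $K$.
\end{claim}
\begin{proof}
We extend a generic sequence of length $j<K$, starting with the empty one. For $U\subseteq[j]$ with $|U|<r$, call $x\in\cX$ \emph{bad} for $(U,b)$ if $\Pr[E_{U,b}\text{ and }f(S,x)=b]>(3/4)^{|U|+1}$. Such an $x$ satisfies
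\[
\E_S\bigl[\mathbf 1_{E_{U,b}}\cdot b f(S,x)\bigr]>2(3/4)^{|U|+1}-(3/4)^{|U|}\ge\tfrac12(3/4)^r>2^{-\lambda^3}.
\]
Average this over the bad strings. Definition~\ref{def:hard} shows that there are fewer than $2^{k|I|/2}$ of them. There are at most $2^{K+1}<2^{k|I|/4}$ pairs $(U,b)$. So some $x\in\cX$ is bad for no pair, and we append it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Given a certificate, choose a generic sequence $x_1,\dots,x_K$ in $\cX$. By (b), at least $\rho mK$ pairs $(Q,j)$ have $P_Q\cap D_{x_j}=\emptyset$. So at least $g=\lceil\rho m/2\rceil$ queries each occur in at least $\rho K/2\ge r$ such pairs.

Keep exactly $g$ of these queries. Rename the cells in their sets $P_Q$ as elements of $[gt]$, and delete all other cells from the sets $D_{x_j}$. A \emph{configuration} is what remains: the strings $x_j$, the sets $D_{x_j}$, and the $g$ triples $(Q,P_Q,b_Q)$. We have $gt+1\le N^2$ and $g\ge N^{1.9}/2$. So the logarithm of the number of possible configurations is at most
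\[
K\bigl(kN+1+2\lambda N^{3/2}\bigr)+g\bigl(2\lambda+2\lambda t+1\bigr)\le0.03\,g\lambda^3 .
\]

Fix a configuration. By (a), it can arise only if each of its $g$ queries has $S_Q\in E_{U,b_Q}$ for a specified set $U$ of size $r$. The sequence is generic and the $S_Q$ are independent. So this has probability at most $(3/4)^{rg}\le2^{-0.4g\lambda^3}$. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $B\le N^{1/100}$, combine Theorems~\ref{thm:sim} and~\ref{thm:comb}. For larger $B$, the claimed bound is at most $10^4c$, so it suffices to show $t_q\ge1$. By Definition~\ref{def:hard} with $\cX=\Sigma^N$, the function $f(S_1,\cdot)$ is non-constant on $\Sigma^N$ with probability $1-o(1)$. In that case a probe is necessary.
\end{proof}

\section{Application to the Multiphase Problem}

The position of an inserted element carries $\Theta(\log n)$ bits, so we may take $k=\Theta(\log n)$.

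\begin{proof}[Proof of Corollary~\ref{cor:ip}]
Let $N=\lfloor n^{\min\{\gamma,1\}/2}\rfloor$ and $k=\lfloor\frac12\log n\rfloor$. Identify $[N]\times\Sigma$ with a subset of $[n]$. We append $x_j$ by inserting $(j,x_j)$, so the map $x\mapsto T(x)$ is injective.

Let $f(S,x)=(-1)^{|S\cap T(x)|}$, with $S$ uniform. Distinct characters are orthogonal, so
\[
\E_S\bigl|\E_{x\in\cX}f(S,x)\bigr|\le\Bigl(\E_S\bigl(\E_{x\in\cX}f(S,x)\bigr)^2\Bigr)^{1/2}=|\cX|^{-1/2}.
\]
For the sets in Definition~\ref{def:hard}, this is at most $2^{-N^{1/3}/4}$. Hence $f$ is hard. Theorem~\ref{thm:main} gives the trade-off, because $\log N$ and $k$ are both $\Theta(\log n)$.

In the first special case, $B=O(1)$. In the second, either $t_u>\log^2n$ or $B\le2+w+\log\log n$.
\end{proof}

\section{Limits of the Multiphase Program}

The two constructions below are independent of each other. Notation is local to each subsection.

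\subsection{Fast Queries: Proof of Theorem~\ref{thm:query}}

\paragraph{Notations}
Put $\eta=\eps/4$ and $q=2^{\lceil2(C+2)/\eta\rceil}$. Choose an odd constant $\kappa=2r+1\ge3$ so large that $\nu=2^\kappa$ and $d=q\kappa$ satisfy $2d\le\nu^\eta$. Pad $n$ by at most a constant factor, so that $n=\nu^L$. Put $s=\lfloor\eta L\rfloor$.

Write a word $u\in[q]^\kappa$ as a vector in $\F_2^d$, using one unit vector for each symbol. We write $\dist(u,u')$ for the number of differing symbols. Let $\cG$ be the set of $d\times\nu$ matrices whose columns are such vectors.

We handle the queries in batches of size $m_1=|\cG|^L=n^{\nu\log q}$, padding the last batch with empty sets. With $\gamma=\nu\log q+1$, there are at most $2m/m_1$ batches. Within a batch, we label the queries by $i=(G_1,\dots,G_L)\in\cG^L$.

\subsubsection{The Gadget}

Let $G\in\cG$ have $j$-th column $u$, and let $e_j\in\F_2^\nu$ be the $j$-th unit vector. Define
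\[
\omega_{G,j}=u^{\top}G,\qquad\phi_{G,j}=\omega_{G,j}+e_j .
\]
The vector $\omega_{G,j}$ lies in the row space of $G$. Write $G\sim_jG'$ if the two matrices agree outside column $j$ and their $j$-th columns $u,u'$ are at odd distance.

\begin{claim}\label{cl:row}
If $G\sim_jG'$, then $\phi_{G',j}$ lies in the row space of $G$.
\end{claim}
\begin{proof}
We have $\langle u',u+u'\rangle\equiv\dist(u,u')\equiv1\pmod 2$. Hence $u'^\top G'=u'^\top G+e_j$, and so $\phi_{G',j}=u'^\top G$.
\end{proof}

Fix a prime $p$ with $(2\nu)^L<p\le2(2\nu)^L$, and let $\pi(z)=\prod_{a=1}^r(1-z/(2a))\in\F_p[z]$. Define a $\cG\times\cG$ matrix $M_j$ over $\F_p$ as follows. If $G$ and $G'$ agree outside column $j$, let $M_j(G,G')=\pi(\dist(u,u'))$. Otherwise let $M_j(G,G')=0$. This matrix has two properties.
\begin{enumerate}
\item[(M1)] The matrix $\mathrm{Id}-M_j$ is supported on pairs with $G\sim_jG'$. This holds because $\pi(0)=1$ and $\pi$ vanishes at all other even distances.
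\item[(M2)] Each column of $M_j$, as a function of $G$, is a sum of functions that each ignore $r+1$ of the symbols in column $j$ of $G$. This holds because $\dist(u,u')$ is a sum of $\kappa$ functions of one symbol each, and $\pi$ has degree $r$.
\end{enumerate}

\subsubsection{The Tensor Power}

View $T$ and the sets $S_i$ as vectors in $(\F_2^\nu)^{\otimes L}$. Let $\theta=(\vec\jmath,R)$ range over all $\vec\jmath\in[\nu]^L$ and $R\subseteq[L]$. Let $v_\theta(i)$ be the tensor whose $l$-th factor is $\phi_{G_l,j_l}$ for $l\in R$ and $\omega_{G_l,j_l}$ for $l\notin R$. Summing over $R$ gives $e_{j_1}\otimes\dots\otimes e_{j_L}$.

Define the bit
\[
y_\theta(i)=S_i[\vec\jmath\,]\cdot\langle v_\theta(i),T\rangle\in\{0,1\},
\]
where the inner product is over $\F_2$. The answer to query $i$ is the parity of the integer $Y(i)=\sum_\theta y_\theta(i)$. Since $0\le Y(i)\le(2\nu)^L<p$, it suffices to find $Y(i)$ in $\F_p$.

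For $Z\subseteq R$, let $F_{\theta,Z}$ be the Kronecker product whose $l$-th factor is $M_{j_l}$ for $l\in Z$, is $\mathrm{Id}-M_{j_l}$ for $l\in R\setminus Z$, and is $\mathrm{Id}$ for $l\notin R$. These matrices sum over $Z$ to the identity. So, over $\F_p$,
\[
Y=\underbrace{\sum_\theta\sum_{|Z|\le s}F_{\theta,Z}\,y_\theta}_{Y_{\rm low}}+\underbrace{\sum_\theta\sum_{|Z|>s}F_{\theta,Z}\,y_\theta}_{Y_{\rm high}} .
\]

\paragraph{The low part}
Store the bit $\langle z_1\otimes\dots\otimes z_L,T\rangle$ for all $z_1,\dots,z_L\in\F_2^\nu$. This takes $2^{\nu L}\le m_1/q^{\kappa L}\le m_1/n^{C+1}$ bits. Query $i$ reads the bits of those tensors in which at most $s$ of the factors are arbitrary unit vectors, and every other factor $z_l$ is a row of $G_l$. There are at most $2^Ld^L\nu^s\le n^{2\eta}$ of them.

Suppose that $|Z|\le s$ and $F_{\theta,Z}(i,i')\ne0$. Then $G'_l=G_l$ for $l\notin R$, and (M1) gives $G_l\sim_{j_l}G_l'$ for $l\in R\setminus Z$. By Claim~\ref{cl:row}, the $l$-th factor of $v_\theta(i')$ lies in the row space of $G_l$ for every $l\notin Z$. So $v_\theta(i')$ is a sum of tensors whose bits were read. Since $S_{i'}$ is public, the query knows $y_\theta(i')$. It therefore knows $Y_{\rm low}(i)$.

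\paragraph{The high part}
A \emph{pattern} consists of $s+1$ indices $l\in[L]$ and, for each of them, one column of $G_l$ and $r+1$ symbol positions in that column. There are at most $2^L(\nu2^\kappa)^{s+1}=O(n^{3\eta})$ patterns.

If $|Z|>s$, then (M2) shows that every column of $F_{\theta,Z}$ is a sum of functions of $i$ that each ignore the symbols of some pattern. By linearity, $Y_{\rm high}$ is a sum of such functions, one for each pattern. Store each of them as a table over $\F_p$. A table has
\[
m_1q^{-(r+1)(s+1)}\le m_1q^{-\kappa\eta L/2}\le m_1/n^{C+2}
\]
entries of $O(\log n)$ bits. The query finds $Y_{\rm high}(i)$ by reading one entry from each table.

Over all batches we store $O(m/n^{C+1})$ bits, and a query reads $O(n^{3\eta}\log n)$ bits at fixed positions. This proves the theorem for Inner Product.

\paragraph{Disjointness}
If $S_i$ meets $T$, then a uniformly random subset of $T$ has odd intersection with $S_i$ with probability $1/2$. So for each batch there are $\lfloor\log m_1\rfloor+1=O(\log n)$ subsets of $T$ such that every $S_i$ that meets $T$ has odd intersection with one of them. Encode each of these subsets as above. Space and query time grow by a factor $O(\log n)$, and stay below $m/n^C$ and $n^\eps$. \qed

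\subsection{Fast Updates: Proof of Theorem~\ref{thm:update}}

The previous construction saves only a small part of the exponent of $m$. To save almost all of it, we need a gadget in which neighboring queries have to agree on very little.

\paragraph{Notations}
We choose a large integer constant $\sigma\ge4$, and then a much larger constant $\kappa$. Put $h=\kappa^2$ and $g=50\sigma$. Let $\K$ be a prime field with $n<|\K|\le2n$. It suffices to compute $|S_Q\cap T|$ in $\K$.

Fix a prime $p\in(h/\sigma,2h/\sigma]$. For $A,A'\in\{0,1\}^{\kappa\times\kappa}$, let
\[
M(A,A')=1-\dist(A,A')^{p-1}\in\F_p .
\]
The diagonal entries of $M$ are $1$. An off-diagonal entry is nonzero only if $\dist(A,A')=sp$ for some $s\in[\sigma]$. Each column is a multilinear polynomial of degree less than $p$ in the entries of $A$. Hence $\rank M\le2^{H_2(2/\sigma)h}$.

\subsubsection{The Gadget}

Let $\cR_D$ be the space of polynomials over $\K$ of degree at most $D$ in the $2\kappa$ variables $z=(z_1,\dots,z_\kappa,z_1',\dots,z'_\kappa)$. Let $\cA_D$ be its interpolation set from Fact~\ref{fact:interp}. We identify a matrix $A$ with the polynomial $A(z)=\sum_{b,c}A_{bc}z_bz_c'$.

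Let $V$ be the space of linear forms on pairs $(u,v)\in\cR_{2\kappa}\times\cR_{2\kappa+2}$. The map $(u,v)\mapsto(u,v+Au)$ is invertible. So for each $A$, the forms
\[
\xi_a(u,v)=u(a)\quad(a\in\cA_{2\kappa}),\qquad
\omega_{A,a}(u,v)=v(a)+A(a)u(a)\quad(a\in\cA_{2\kappa+2})
\]
are a basis $\cB_A$ of $V$. Let $W_A$ be the span of the $\omega_{A,a}$. It consists of all linear functions of $v+Au$. Since $\binom{4\kappa+2}{2\kappa}\le4\binom{4\kappa}{2\kappa}$, the forms $\xi_a$ make up a fraction $\alpha\ge1/5$ of the basis.

The \emph{type} of an element of $\cB_A$ consists of its kind ($\xi$ or $\omega$), its point $a$, and the first-order Taylor polynomial $H$ of $A$ at $a$. The type determines the form. The value and the $2\kappa$ partial derivatives of $A$ at $a$ are integers in $[0,(2\kappa+2)^2]$. So over all $2^{\kappa^2}$ matrices $A$, the number of types is only $\Gamma=2^{O(\kappa\log\kappa)}$.

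\begin{lemma}\label{lem:gadget}
For every type $(\xi,a,H)$ and every affine function $\chi(A)=\chi_0+\sum_{b,c}\chi_{bc}A_{bc}$, there is $\phi\in V$ such that
\[
\phi\in\chi(A)\,\xi_a+W_A
\]
for every $A$ whose first-order Taylor polynomial at $a$ is $H$.
\end{lemma}
\begin{proof}
Let $\partial_{bc}=\partial^2/\partial z_b\partial z_c'$, and set
\[
\phi(u,v)=\chi_0u(a)-\sum_{b,c}\chi_{bc}\,\partial_{bc}(v+Hu)(a).
\]
Since $A$ is a quadratic form, $A(z)-H(z)=A(z-a)$. Thus $v+Hu=(v+Au)-A(z-a)u$. The first term contributes an element of $W_A$. For the second, $\partial_{bc}\bigl(A(z-a)u\bigr)(a)=A_{bc}u(a)$.
\end{proof}

We apply the lemma to $\chi_{A',s}(A)=sp-\dist(A,A')$ for $s\in[\sigma]$. This is an affine function of the $0/1$ matrix $A$. At $A=A'$ it equals $sp\le2h$, which is nonzero in $\K$ for large $n$.

\subsubsection{The Tensor Power}

Let $L=\lceil20\gamma\log n/h\rceil$. Label the queries by words $i=(A_1,\dots,A_L)$, any two of which agree in at most $L/10$ positions. Each word excludes at most $2^L2^{0.9hL}$ words. So a greedy choice gives at least $2^{hL/20}\ge m$ labels. Define the $m\times m$ matrix $\mathbf M(i,i')=\prod_lM(A_l,A_l')$, which has rank at most $(\rank M)^L$.

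Consider $V^{\otimes gL}$, with its factors divided into $L$ groups of size $g$. A label $i$ gives a product basis $\cB_i$, which uses $\cB_{A_l}$ throughout group $l$. The \emph{type} of a basis tensor is the sequence of the types of its factors, and it determines the tensor. The \emph{weight} of a basis tensor is its number of $\xi$-factors.

Call a tensor, and its type, \emph{central} if its weight is within $L$ of $\alpha gL$. Let $W_i$ be the span of the non-central tensors of $\cB_i$. By Fact~\ref{fact:hoeffding}, these are at most a $2e^{-2L/g}$ fraction of $\cB_i$.

Suppose that $\cB_i$ has a tensor of central type $\theta$. In each group, number its $\xi$-factors cyclically by $1,\dots,\sigma,1,\dots$. Replace each factor of group $l$ numbered $s$ by the form that Lemma~\ref{lem:gadget} gives for its type and for $\chi_{A_l,s}$. Call the resulting tensor $\phi_\theta(i)$.

\begin{lemma}\label{lem:tensor}
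\begin{enumerate}
\item[(a)] For each $i$, the tensors $\phi_\theta(i)$ together with $W_i$ span $V^{\otimes gL}$.
\item[(b)] If $i\ne i'$, the central type $\theta$ occurs in both $\cB_i$ and $\cB_{i'}$, and $\mathbf M(i,i')\ne0$, then $\phi_\theta(i')\in W_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gadget}, $\phi_\theta(i)$ is a nonzero multiple of the basis tensor of type $\theta$, plus a combination of tensors of $\cB_i$ of smaller weight. Induction on the weight gives (a).

For (b), expand $\phi_\theta(i')$ in $\cB_i$. Since the types agree, its $\omega$-factors in group $l$ lie in $W_{A_l}$. Let $w_l$ be the number of replaced factors in group $l$.

If $A_l\ne A'_l$, then $\dist(A_l,A_l')=sp$ for some $s\in[\sigma]$, so $\chi_{A_l',s}(A_l)=0$. By Lemma~\ref{lem:gadget}, all factors of this group numbered $s$ lie in $W_{A_l}$. There are at least $w_l/\sigma-1$ of them.

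The groups with $A_l=A_l'$ contain at most $gL/10$ factors in total. So the number of replaced factors that lie in their $W_{A_l}$ is at least
\[
\frac{\alpha gL-L-gL/10}{\sigma}-L\ \ge\ 5L-\frac L\sigma-L\ \ge\ 3L .
\]
Every tensor in the expansion therefore has weight at most $\alpha gL+L-3L$, and is non-central.
\end{proof}

\subsubsection{The Data Structure}

We have $\Gamma^g\rank M\le2^{\mu h}$, where $\mu=O(\sigma\log\kappa/\kappa)+H_2(2/\sigma)$. Choose $\sigma$, and then $\kappa$, so that $\mu\le\eps/(100\gamma)$. For large $n$,
\begin{equation}\label{eq:Delta}
\Gamma^{gL}\rank\mathbf M=O(n^{\eps/5})\le\Delta:=\lceil n^{\eps/4}\rceil .
\end{equation}

Let $\nu=\dim V^{\otimes gL}\le\Gamma^{gL}\le\Delta$. Identify $V^{\otimes gL}$ with the space of linear forms on $\K^\nu$. Pad the indicator vector of $T$ with zeros, cut it into \emph{blocks} of $\nu$ bits, and group these into \emph{segments} of $\Delta^2$ blocks.

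Fix a segment, with blocks $T_1,\dots,T_{\Delta^2}$. By Lemma~\ref{lem:tensor}(a), the linear form that $S_i$ defines on block $j$ can be written as
\[
\psi_{i,j}+\sum_\theta c_{i,j,\theta}\,\phi_\theta(i),\qquad\psi_{i,j}\in W_i .
\]
These expressions depend only on $\vec S$. For each central type $\theta$, put
\[
y_\theta(i)=\sum_jc_{i,j,\theta}\,\phi_\theta(i)(T_j)\in\K,
\]
with $y_\theta(i)=0$ if $\theta$ does not occur in $\cB_i$. Let $y_{\theta,b}\in\{0,1\}^m$ list the $b$-th binary digits of these $m$ values. For the segment we store:
\begin{enumerate}
\item its bits;
\item for each block and each type, the value of the tensor of that type on the block;
\item for each $\theta$ and $b$, the vector $\mathbf My_{\theta,b}\in\F_p^m$, written in a fixed basis of the column space of $\mathbf M$.
\end{enumerate}
By \eqref{eq:Delta}, item 3 takes $O(\Delta\log n)$ bits, and the three items together take $O(\Delta^3\log n)$ bits.

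\paragraph{Updates}
An update reads item 1 of its segment and rewrites all three items. This costs $O(\Delta^3\log n)\le n^\eps$ probes.

\paragraph{Queries}
In each segment, query $i$ reads all of item 3. From item 2 it reads the values of the non-central tensors of $\cB_i$. It can then evaluate every form in $W_i$ on every block.

Let $\theta$ be a central type that occurs in $\cB_i$. Consider any $i'\ne i$ with $\mathbf M(i,i')\ne0$. Either $\theta$ does not occur in $\cB_{i'}$, and then $y_\theta(i')=0$, or Lemma~\ref{lem:tensor}(b) lets the query compute $y_\theta(i')$. So it recovers each digit of $y_\theta(i)$ from the identity
\[
y_{\theta,b}(i)=(\mathbf My_{\theta,b})(i)-\sum_{i'\ne i}\mathbf M(i,i')\,y_{\theta,b}(i')\qquad\text{in }\F_p .
\]
The segment contributes $\sum_j\psi_{i,j}(T_j)+\sum_\theta y_\theta(i)$ to $|S_i\cap T|$, and this is now known.

There are $O(n/(\nu\Delta^2))$ segments. The total number of probes is therefore
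\[
O\bigl(n\log n\cdot(\Delta^{-1}+e^{-2L/g})\bigr).
\]
Since $L=\Theta(\log n)$ and $g$ is constant, this is at most $n^{1-\delta}$ for some $\delta>0$ that depends only on $\gamma$ and $\eps$. No probed address depends on the memory contents. \qed

\begin{remark}\label{rem:circuit}
Take $m=n$ and $\eps=1/2$. The memory has $O(n\Delta\log n)$ bits, and each depends on at most $\Delta^3$ bits of $T$. Use these bits as the middle layer of a circuit. It follows that every $n\times n$ matrix over $\F_2$ is computed by a depth-two circuit with arbitrary gates and $n^{2-\Omega(1)}$ wires. Linear circuits need $\Omega(n^2/\log n)$ wires for almost all matrices.
\end{remark}

\end{document}
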